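# FRACTIONAL BROWNIAN MOTION: THE EXACT HÖLDER THRESHOLD FOR PATHWISE UNIQUENESS OF ELLIPTIC EQUATIONS

Claude

*Autonomous unpublished manuscript*

We determine how much Hölder regularity of a nondegenerate matrix $\sigma$ is needed for pathwise uniqueness of $dX=\sigma(X)\,d^\circ B$, where $B$ is a fractional Brownian motion with Hurst index $H>\frac12$. Uniqueness holds in every dimension when $\sigma$ is locally Hölder continuous of order $\frac1{2H}$. In every dimension $d\ge2$ we exhibit a coefficient, arbitrarily close to the identity, which misses this regularity only by the square of an iterated logarithm and for which no initial point admits a strong solution. This proves two conjectures of Matsuda and Mayorcas. Both results come from an Itô type expansion of the logarithm of the distance between two solutions.

## 1. Introduction.

This paper concerns the equation

$$(1)\qquad X_t=x+\int_0^t\sigma(X_s)\,d^\circ B_s,\qquad x\in\mathbb R^d,$$

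where $B$ is an $m$-dimensional fractional Brownian motion with Hurst index $H\in(\frac12,1)$ and $\sigma$ is a $d\times m$ matrix of rank $d$. If $\sigma$ is $\gamma$-Hölder continuous with $\gamma>\frac1H-1$, the symmetric integral in (1) is a Young integral [17, 20]. If $\sigma$ is also bounded, weak solutions exist. We ask for which $\gamma$ the noise determines the solution.

For $d=m=1$ the answer is contained in the work of Coviello and Russo [5], Section 4.7. They change variables so that the coefficient becomes constant, and obtain uniqueness in the whole range $\gamma>\frac1H-1$. Systems admit no such change of variables. The deterministic theory of Lyons [14] requires $\gamma>\frac1H$, and the examples of Davie [6] show that this exponent cannot be lowered if one uses only the Hölder continuity of the driver.

The law of $B$ gives more. Matsuda and Perkowski [16] went below $\frac1H$ by extending Lê's stochastic sewing lemma [12], and Matsuda and Mayorcas [15] proved pathwise uniqueness for $\gamma>\frac1{2H}$. This leaves the interval $\frac1H-1<\gamma\le\frac1{2H}$. In Remark 1.5 of [15] it is conjectured that uniqueness fails below $\frac1{2H}$, and that it holds at $\frac1{2H}$. We prove both statements.

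The counterexample is explicit. In the plane, let $e_j=(\cos\frac{j\pi}3,\sin\frac{j\pi}3)$, let $e_j^\perp$ be its rotation by a right angle, and for a small $\varepsilon>0$ set

$$(2)\qquad \sigma(x)=I+\varepsilon\sum_{j\ge1}\frac{(\log j)^2}{(j!)^{1/(2H)}}\,\sin(j!\,e_j\cdot x)\;e_j^\perp(e_j^\perp)^{\top}.$$

Splitting the series at $j!\approx1/r$ gives, for small $r=|x-y|$,

$$(3)\qquad |\sigma(x)-\sigma(y)|\le C\varepsilon\,r^{1/(2H)}\big(\log\log\tfrac1r\big)^2 .$$

The mechanism is the following. The difference of two solutions satisfies a linear equation driven by integrals of $\nabla\sigma$ against $B$. A component of $\sigma$ with frequency $N$ and amplitude $N^{-1/(2H)}$ contributes an integral with zero quadratic variation. On time scales longer than $N^{-1/H}$, however, this integral behaves like a martingale whose bracket grows at a rate of order one. Martingales attached to distant frequencies are almost orthogonal.

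Two solutions at distance $r$ feel the frequencies below $1/r$. For a $\frac1{2H}$-Hölder coefficient their logarithmic rate of separation is therefore at most of order $\log\frac1r$, which satisfies Osgood's condition. For (2) the rate is of order $\log\frac1r\,(\log\log\frac1r)^3$, which does not.

Several ideas come from earlier work. The linearization is the one used in [12, 15, 16], and averaging along fractional paths goes back to Catellier and Gubinelli [4]. Our decomposition into a martingale and a corrector follows Gordin [9]. We compute the corrector by applying the Itô formula to the predictions of $B$, as in Viens and Zhang [18]. Hairer and Li [10] showed that rapidly varying coefficients can turn fractional noise into a Brownian flow. Stretching by incompressible Brownian flows, and splitting of trajectories by rough ones, are known from Baxendale and Harris [3] and Le Jan and Raimond [13]. The closest counterexamples are those of Barlow [2], for scalar Itô equations, and of Hess-Childs and Rowan [11], for additive noise with a time-dependent drift.

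Our results are the following.

- Pathwise uniqueness holds for (1) if $\sigma$ has full rank and is locally $\frac1{2H}$-Hölder continuous (Theorem 4.3).
- For (2), solutions started at distinct points separate, with high probability, to a distance that does not depend on how close those points were (Proposition 4.4).
- For (2) and its extension to any dimension $d\ge2$, the conditional law of any solution given the noise has no atom. In particular there is no strong solution, from any initial point and on any time interval (Theorem 4.5).

Thus, for $d=m\ge2$ and $\gamma>\frac1H-1$, pathwise uniqueness holds for all elliptic $\gamma$-Hölder coefficients if and only if $\gamma\ge\frac1{2H}$. We do not locate the transition between the modulus $r^{1/(2H)}$ and the modulus (3).

Section 2 fixes the notation and collects standard estimates. Section 3 studies oscillatory integrals and derives the expansion. Section 4 applies it to equation (1).

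## 2. Definitions, notation and basic estimates.

We work on $[0,T]$ with $T\le1$; uniqueness on longer intervals follows by self-similarity. Set

$$\kappa=H-\tfrac12,\qquad \nu=\tfrac12-\tfrac\kappa2,\qquad \eta=\tfrac12\nu(1-H),$$

so that $1-H<\nu<\frac12$. We write $S_{s,t}=S_t-S_s$. Whenever two times $s\le t$ appear, $\ell$ stands for $t-s$.

The norm of $L^p(\Omega)$ is $\|\cdot\|_p$. Every hypothesis or conclusion involving this norm is meant for all finite $p\ge2$. The constant in $\lesssim$ may depend on $p$, $H$, the dimensions and the constants in the hypotheses. It never depends on times, on frequencies, or on the integer $n$ introduced below.

The filtration $(\mathcal F_t)_{t\in\mathbb R}$ satisfies the usual conditions, and $E_t$ denotes conditional expectation given $\mathcal F_t$. Let $W$ be a two-sided $m$-dimensional $(\mathcal F_t)$-Brownian motion. The process $B$ is given by $B_0=0$ and

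$$(4)\qquad B_{s,t}=\int_{-\infty}^t\big(K(t-r)-K(s-r)\big)\,dW_r,\qquad K(u)=c_H(u^+)^{\kappa}.$$

For $u>0$ put

$$(5)\qquad \beta_t(u)=\int_{-\infty}^tK'(t+u-r)\,dW_r,\qquad b_t(u)=\int_0^u\beta_t(v)\,dv=E_tB_{t,t+u},$$

and $\varrho(u)=\int_0^uK^2=cu^{2H}$. Then $\|\beta_t(u)\|_p\lesssim u^{H-1}$.

From now on we omit the circle in Young integrals. They are limits of left-point Riemann sums, so they agree with Itô integrals whenever both are defined.

LEMMA 2.1. *Let $S,S'$ have Hölder paths with exponents whose sum exceeds one. Let $\|S\|_{p,h}$ be the supremum of $\|S_{u,u'}\|_p$ over subintervals of $[s,t]$ of length at most $h$. Then*

$$\Big\|\int_s^tS_{s,r}\,dS'_r\Big\|_p\le\sum_{k\ge1}2^k\,\|S\|_{2p,2^{-k}\ell}\,\|S'\|_{2p,2^{-k}\ell}.$$

PROOF. Inserting a point $u$ in an interval $[u',u'']$ changes the Riemann sum by $S_{u',u}S'_{u,u''}$. Refine dyadically and use Fatou's lemma. $\square$

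LEMMA 2.2. *Let $S$ be progressively measurable and $0<h\le1$. If $\|S_r\|_p\lesssim1$ for all $r$, and $\|E_{r-h}S_r\|_p\lesssim\delta$ for $r\ge h$, then $\|\int_s^tS_r\,dr\|_p\lesssim\delta+h^{1/2}$.*

PROOF. The interval $[0,h]$ contributes $O(h)$. For $k\ge1$, integrate $S_r-E_{r-h}S_r$ over $[kh,(k+1)h]\cap[s,t]$. The resulting variables have norm $O(h)$. Those with $k$ of a given parity are martingale differences, so Burkholder's inequality applies. $\square$

The *spectrum* of a bounded function is the support of its Fourier transform. If the spectrum of $F$ lies in $\{cN\le|\xi|\le CN\}$ and $\mathcal N$ is a standard Gaussian vector, then

$$(6)\qquad \|\nabla^kF\|_\infty\lesssim N^k\|F\|_\infty,\qquad \|F\|_\infty\lesssim N^{-1}\|\nabla F\|_\infty,\qquad \|EF(\cdot+\sqrt v\,\mathcal N)\|_\infty\lesssim e^{-c'vN^2}\|F\|_\infty .$$

See [1], Lemmas 2.1 and 2.4.

We also need two facts about linear equations. Let $G$ be a path of square matrices, Hölder continuous of order greater than $\frac12$, and let $\Xi$ be a nonvanishing solution of $d\Xi=dG\,\Xi$. For a matrix index $a=(k,l)$ put $V_a=x_l\partial_k$. Repeated matrix indices are summed. Define

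$$\mathbb G^{ab}_{s,t}=\int_s^tG^a_{s,r}\,dG^b_r,\qquad \Gamma_{s,t}=\sup_{s\le u<u'\le t}\Big(\frac{\ell}{u'-u}\Big)^{2/5}\big(|G_{u,u'}|+|\mathbb G_{u,u'}|^{1/2}\big).$$

Throughout, $\varphi(x)=\log|x|$.

PROPOSITION 2.3. 1. *If $\psi=\varphi$, or if $\psi$ is smooth away from the origin and homogeneous of degree zero, then*

$$(7)\qquad \big|\psi(\Xi_t)-\psi(\Xi_s)-V_a\psi(\Xi_s)G^a_{s,t}-V_aV_b\psi(\Xi_s)\mathbb G^{ab}_{s,t}\big|\le C_\psi\Gamma_{s,t}^3 .$$

2. *If $G$ is random and $\|G_{u,u'}\|_p+\|\mathbb G_{u,u'}\|_p^{1/2}\lesssim \delta\,((u'-u)/\ell)^{9/20}$ on $[s,t]$, then $\|\Gamma_{s,t}\|_p\lesssim \delta$.*

PROOF. The pair $(\Xi/|\Xi|,\psi(\Xi))$ solves an equation driven by $G$ whose coefficients are smooth functions of the first component. After a cutoff away from the unit sphere, they are bounded with all their derivatives. Thus (7) is Davie's estimate for the second order Euler approximation; see [6] and [8], Chapter 10. The second statement is the Kolmogorov criterion for rough paths ([7], Theorem 3.1), after rescaling. $\square$

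## 3. Oscillatory integrals along processes driven by fractional Brownian motion.

### 3.1. *The corrector.*

Fix $\lambda>0$. A $d\times m$ matrix $A$ is called *elliptic* if $\lambda I\le AA^\top\le\lambda^{-1}I$.

DEFINITION 3.1. An *elliptic pair* $(Y,A)$ consists of continuous adapted processes such that each $A_t$ is elliptic, $\|A_{s,t}\|_p\lesssim\ell^\nu$, and $Y=Y_0+\int_0^\cdot A\,dB$.

A *wave of frequency* $N\ge1$ is a function $f:\mathbb R^d\to\mathbb C^m$ with spectrum in $\{N/2\le|\xi|\le2N\}$ such that

$$\|f\|_\infty\le N\tau^{1/2},\qquad\text{where }\tau=N^{-1/H}.$$

By Lemma 2.1, an elliptic pair satisfies

$$(8)\qquad \|Y_{s,t}-A_sB_{s,t}\|_p\lesssim\ell^{H+\nu},\qquad \|Y_{s,t}\|_p\lesssim\ell^H .$$

Fix a wave $f$. For $y\in\mathbb R^d$ and an elliptic matrix $A$, define functions of $w\in\mathbb R^m$ by

$$F(w)=f(y+Aw),\qquad F_u(w)=EF\big(w+\sqrt{\varrho(u)}\,\mathcal N\big).$$

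For $\beta:(0,\infty)\to\mathbb R^m$ put $b(u)=\int_0^u\beta$ and $|\beta|_N=N\int_0^\infty e^{-u/\tau}|\beta(u)|\,du$. Since $N\tau^H=1$, the process (5) satisfies $\|\,|\beta_t|_N\|_p\lesssim1$. Set

$$\mathcal U(y,A,\beta)=\int_0^\infty\Big[F_u\cdot\beta(u)+\tfrac12K(u)^2\operatorname{div}F_u\Big](b(u))\,du,$$

$$\mathcal Z(y,A,\beta)=\int_0^\infty\Big[K'(u)F_u+K(u)\nabla\Big(F_u\cdot\beta(u)+\tfrac12K(u)^2\operatorname{div}F_u\Big)\Big](b(u))\,du .$$

The dot product is bilinear, also for complex vectors.

LEMMA 3.2. *For elliptic $A$ and $A'$,*

$$(9)\qquad \tau^{-1/2}|\mathcal U(y,A,\beta)|+|\mathcal Z(y,A,\beta)|\lesssim1+|\beta|_N .$$

*When $(y,A,\beta)$ is replaced by $(y',A',\beta')$, both $\tau^{-1/2}\mathcal U$ and $\mathcal Z$ change by at most*

$$(10)\qquad C(1+|\beta|_N+|\beta'|_N)^2\big(N|y-y'|+|A-A'|+|\beta-\beta'|_N\big).$$

PROOF. By ellipticity, the spectrum of $F$ lies in an annulus of size $N$. We have $N^2\varrho(u)=c(u/\tau)^{2H}$ and $2H>1$, so (6) gives

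$$\|\nabla^kF_u\|_\infty\lesssim N^{k+1}\tau^{1/2}e^{-4u/\tau}.$$

Since $K'$ is integrable at zero and $N\tau^H=1$, (9) follows.

Differentiation in $y$ costs a factor $N$. Differentiation in $\beta$, in a direction $\tilde\beta$, either replaces $\beta$ by $\tilde\beta$ or costs a factor $N|\int_0^u\tilde\beta|\le e^{u/\tau}|\tilde\beta|_N$. For the dependence on $A$, let $F^{(k)}(w)=\partial_kf(y+Aw)$. Gaussian integration by parts gives

$$\partial_{A_{kl}}F_u(w)=w_lF^{(k)}_u(w)+\varrho(u)\,\partial_lF^{(k)}_u(w).$$

Hence differentiation in $A$ costs a factor $1+N|b(u)|+N^2\varrho(u)\lesssim e^{u/\tau}(1+|\beta|_N)$.

If $|A-A'|\le\sqrt\lambda/2$, the segment joining $A$ and $A'$ is elliptic with constant $\lambda/4$, and these bounds prove (10). Otherwise (10) follows from (9). $\square$

LEMMA 3.3. *Let $y$ and the elliptic matrix $A$ be $\mathcal F_s$-measurable, and put $\bar Y_r=y+AB_{s,r}$. Then*

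$$(11)\qquad \int_s^tf(\bar Y_r)\cdot dB_r=\mathcal U(y,A,\beta_s)-\mathcal U(\bar Y_t,A,\beta_t)+\int_s^t\mathcal Z(\bar Y_r,A,\beta_r)\cdot dW_r .$$

PROOF. For $s\le q<r$, let $\Theta^r_q$ and $\theta^r_q$ be the integrands of $\mathcal U(\bar Y_q,A,\beta_q)$ and $\mathcal Z(\bar Y_q,A,\beta_q)$ at $u=r-q$. Thus

$$\Theta_q^r=\Big[F_{r-q}\cdot\beta_q(r-q)+\tfrac12K(r-q)^2\operatorname{div}F_{r-q}\Big](E_qB_{s,r}).$$

As functions of $q$, the processes $E_qB_{s,r}$ and $\beta_q(r-q)$ are martingales with differentials $K(r-q)\,dW_q$ and $K'(r-q)\,dW_q$. By the heat equation, $F_{r-q}$ and its derivatives, evaluated at $E_qB_{s,r}$, are martingales too. In the Itô formula for $\Theta^r$, the covariation term $KK'\operatorname{div}F_{r-q}$ cancels the term coming from the derivative of $\frac12K(r-q)^2$. Hence $d\Theta_q^r=\theta_q^r\cdot dW_q$.

Integrate from $q=s$ to $q=(r-\delta)\wedge t$, and then over $r>s+\delta$. The stochastic Fubini theorem gives

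$$\int_s^t\Theta_q^{q+\delta}\,dq+\int_{t+\delta}^\infty\Theta_t^r\,dr-\int_{s+\delta}^\infty\Theta_s^r\,dr=\int_s^t\Big(\int_{q+\delta}^\infty\theta_q^r\,dr\Big)\cdot dW_q .$$

By the bounds in the preceding proof, the last three terms converge in $L^2$ as $\delta\to0$ to the corresponding terms of (11).

For fixed $N$, the first term differs by $O(\delta^{2H-1})$ in $L^2$ from $\int_s^tf(\bar Y)\cdot dB^\delta$, where

$$B^\delta_{u,u'}=\int_u^{u'}\beta_q(\delta)\,dq=B_{u,u'}+b_{u'}(\delta)-b_u(\delta)-K(\delta)W_{u,u'}.$$

We have $\|B^\delta_{u,u'}\|_p\lesssim(u'-u)^H$: use the first expression when $u'-u\le\delta$ and the second otherwise. Moreover $B^\delta_{u,u'}\to B_{u,u'}$ in $L^p$. By Lemma 2.1, Riemann sums approximate $\int f(\bar Y)\cdot dB^\delta$ uniformly in $\delta$. This integral therefore converges to the left-hand side of (11). $\square$

### 3.2. *Martingale decomposition.*

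To a wave $f$ and an elliptic pair $(Y,A)$ we attach

$$g=\int_0^\cdot f(Y_r)\cdot dB_r,\qquad Z_r=\mathcal Z(Y_r,A_r,\beta_r),\qquad M=\int_0^\cdot Z_r\cdot dW_r,\qquad R=g-M .$$

By (9), $\|Z_r\|_p\lesssim1$.

PROPOSITION 3.4. *Suppose that, for some $\mu\le1$,*

$$(12)\qquad \|A_{s,t}\|_p\lesssim\mu\,\tau^{1/2}(\ell/\tau)^\nu\qquad\text{whenever }\ell\le\tau .$$

*Then, for all $s\le t$,*

$$(13)\qquad \|g_{s,t}\|_p\lesssim\ell^{1/2}\big(1\wedge\tfrac\ell\tau\big)^\kappa,\qquad \|R_{s,t}\|_p\lesssim(\ell\wedge\tau)^{1/2}+\mu\ell .$$

PROOF. For $\ell\le\tau$, Lemma 2.1 gives

$$\|g_{s,t}\|_p\lesssim N\tau^{1/2}\ell^H+N^2\tau^{1/2}\ell^{2H}\lesssim\ell^{1/2}(\ell/\tau)^\kappa .$$

Since $\|M_{s,t}\|_p\lesssim\ell^{1/2}$ for all $\ell$, it remains only to bound $R_{s,t}$ for $\ell>\tau$.

Divide $[s,t]$ into at most $2\ell/\tau$ intervals of length at most $\tau$. On one of them, $[u,u']$, put $\bar Y_r=Y_u+A_uB_{u,r}$. By (12) and Lemma 2.1,

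$$\|(Y-\bar Y)_{r,r'}\|_p\lesssim\mu\tau^{1/2}(r'-r)^H,\qquad u\le r\le r'\le u'.$$

The process $S=f(Y)-f(\bar Y)$ vanishes at $u$, and

$$|S_{r,r'}|\le\|\nabla f\|_\infty|(Y-\bar Y)_{r,r'}|+\|\nabla^2f\|_\infty|Y_r-\bar Y_r|\,|\bar Y_{r,r'}|.$$

Thus $\|S_{r,r'}\|_p\lesssim\mu\tau N^2(r'-r)^H$. Lemma 2.1 then gives $\|\int_u^{u'}S\cdot dB\|_p\lesssim\mu\tau$.

Now apply (11) on $[u,u']$, and replace $(\bar Y_r,A_u)$ by $(Y_r,A_r)$ on its right-hand side. By (10), this changes the term $\mathcal U$ by $O(\mu\tau)$ and the integrand $\mathcal Z$ by $O(\mu\tau^{1/2})$ in $L^p$. With $U_r=\mathcal U(Y_r,A_r,\beta_r)$, we obtain

$$\|R_{u,u'}+U_{u,u'}\|_p\lesssim\mu\tau .$$

Sum over the intervals and use $\|U_r\|_p\lesssim\tau^{1/2}$. $\square$

### 3.3. *Covariations.*

Consider a second wave $f'$, of frequency $N'\le N$, and a second elliptic pair $(Y',A')$. The objects attached to them carry a prime.

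PROPOSITION 3.5. *Suppose that, for a constant $c>0$,*

$$(14)\qquad |A_r^\top\xi+A_r'^\top\xi'|\ge cN$$

*for all $r$ and all $\xi,\xi'$ in the spectra of $f,f'$ respectively. Then $\|\int_s^tZ_r\cdot Z'_r\,dr\|_p\lesssim\tau^\eta$.*

By ellipticity, (14) holds as soon as $N\ge C_0N'$, where $C_0$ depends only on $\lambda$.

PROOF. Put $\bar\tau=\tau^{1-\nu/2}$. By the choice of $\eta$,

$$(15)\qquad N\bar\tau^{H+\nu}+\bar\tau^\nu+\bar\tau^{1/2}+(\tau/\bar\tau)^H+(\tau/\bar\tau)^{1-H}\lesssim\tau^\eta .$$

Fix $r\ge\bar\tau$ and let $q=r-\bar\tau$. By Lemma 2.2, it suffices to prove $\|E_q[Z_r\cdot Z'_r]\|_p\lesssim\tau^\eta$. For $z\in\mathbb R^m$ set

$$\Psi(z)=\mathcal Z\big(Y_q+A_q(z+B_{q,r}),A_q,\beta_r\big)\cdot\mathcal Z'\big(Y'_q+A'_q(z+B_{q,r}),A'_q,\beta_r\big),\qquad \Phi(z)=E_q\Psi(z).$$

Here $E_q$ is integration over the increments of $W$ on $[q,r]$, with all other data fixed. By (8), (10) and (15), $\|Z_r\cdot Z_r'-\Psi(0)\|_p\lesssim\tau^\eta$.

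The first factor of $\Psi$ is a superposition of translates of $f(Y_q+A_q\,\cdot)$ and its derivatives, and likewise for the second. By (14), the spectrum of $\Psi$, and hence that of $\Phi$, lies in an annulus of size $N$.

Let $e$ be a unit vector, and add to $W$ a drift $\delta\bar\tau^{-1/2}e$ on $[q,r]$. This adds $\delta c_1\bar\tau^He$ to $B_{q,r}$, with $c_1>0$. It adds $\delta\tilde\beta$ to $\beta_r$, where

$$|\tilde\beta(u)|=\bar\tau^{-1/2}\int_u^{u+\bar\tau}K'\le\Big(\int_u^\infty (K')^2\Big)^{1/2}\lesssim u^{H-1}.$$

In particular $|\tilde\beta|_N+|\tilde\beta|_{N'}\lesssim1$. Differentiate the Cameron–Martin formula at $\delta=0$, and bound the derivative in the direction $\tilde\beta$ by Lemma 3.2. This gives

$$\bar\tau^H\|\nabla\Phi\|_\infty\lesssim E_q\Big[(1+|\beta_r|_N+|\beta_r|_{N'})^3\big(1+\bar\tau^{-1/2}|W_{q,r}|\big)\Big].$$

By (6), $\|\Phi(0)\|_p\lesssim N^{-1}\bar\tau^{-H}=(\tau/\bar\tau)^H\lesssim\tau^\eta$. $\square$

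For the counterexample we also need the bracket of a single sinusoid.

PROPOSITION 3.6. *Let $d=1$, $m=2$ and $f(y)=N\tau^{1/2}\cos(Ny)\,\mathbf v$, with $\mathbf v$ a unit vector. There is a function $\chi(A,\mathbf v)$, independent of $N$ and uniformly Lipschitz in the elliptic row $A$, such that*

$$\Big\|\int_s^t\big(|Z_r|^2-\chi(A_r,\mathbf v)\big)\,dr\Big\|_p\lesssim\tau^\eta .$$

*Moreover, $\chi(e^\top,e^\perp)$ has the same value $\chi_0>0$ for all unit vectors $e$.*

PROOF. Let $\mathcal Z^+$ and $Z^+$ correspond to the wave $N\tau^{1/2}e^{iNy}\mathbf v$. Then

$$|Z_r|^2=\tfrac12|\mathcal Z^+(0,A_r,\beta_r)|^2+\tfrac12\operatorname{Re}(Z_r^+\cdot Z_r^+).$$

Proposition 3.5 applies to the last term. Define $\chi(A,\mathbf v)=\frac12E|\mathcal Z^+(0,A,\beta_0)|^2$. It is Lipschitz by Lemma 3.2. It does not depend on $N$, because $N\tau\beta_0(\tau\,\cdot)$ has the law of $\beta_0$.

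With $q=r-\bar\tau$ as before, let $\hat\beta(u)=\int_q^rK'(r+u-v)\,dW_v$. This process is independent of $\mathcal F_q$, and

$$\|\,|\beta_r-\hat\beta|_N\|_p\lesssim N\tau\bar\tau^{H-1}=(\tau/\bar\tau)^{1-H}.$$

Replacing $(A_r,\beta_r)$ by $(A_q,\hat\beta)$ and using (10) and (15), we find

$$\big\|E_q\big[\tfrac12|\mathcal Z^+(0,A_r,\beta_r)|^2-\chi(A_r,\mathbf v)\big]\big\|_p\lesssim\tau^\eta .$$

Lemma 2.2 gives the estimate.

By rotation invariance, $\chi(e^\top,e^\perp)$ does not depend on $e$. Take $N=1$, $A=e^\top$ and $\mathbf v=e^\perp$. The gradient term in $\mathcal Z^+$ is then parallel to $e$, so

$$e^\perp\cdot\mathcal Z^+(0,e^\top,\beta_0)=\int_0^\infty K'(u)\exp\big(-\tfrac12\varrho(u)+i\,e\cdot b_0(u)\big)\,du .$$

This variable has positive expectation, since $b_0(u)$ is a centered Gaussian vector. Hence $\chi_0>0$. $\square$

### 3.4. *An Itô type expansion.*

We now superpose many frequencies.

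DEFINITION 3.7. Let $n\ge3$, and let $(\tau_j,\alpha_j,\mu_j)_{j\ge1}$ be numbers with

$$\tau_1=1,\qquad 0<\tau_{j+1}\le\tau_j/2,\qquad 0\le\mu_j\le1,\qquad 0\le\alpha_j\lesssim(\log n)^2\big(1\wedge\tfrac{\tau_j}{\tau_n}\big)^{1/4}.$$

A sequence $(G^j)$ of continuous adapted square matrix processes, vanishing at zero, satisfies *hypothesis* $(\mathcal S)$ if $G^j=M^j+R^j$, with $M^j$ a continuous martingale, and

$$\begin{aligned}
&\text{(a)}&&\|G^j_{s,t}\|_p\lesssim\alpha_j\ell^{1/2}\big(1\wedge\tfrac\ell{\tau_j}\big)^\kappa,\\
&\text{(b)}&&\|R^j_{s,t}\|_p\lesssim\alpha_j\big((\ell\wedge\tau_j)^{1/2}+\mu_j\ell\big),\\
&\text{(c)}&&\|[M^i,M^j]_{s,t}\|_p\lesssim\alpha_i\alpha_j\big(\ell\,(\tau_j/\tau_i)^\kappa+\ell\wedge\tau_j^\eta\big),\qquad i\le j .
\end{aligned}$$

Condition (c) refers to any entry of $M^i$ and any entry of $M^j$.

Since $\sum_j\alpha_j\tau_j^{-\kappa/4}<\infty$, condition (a) shows that $G=\sum_jG^j$ converges in a Hölder space of order greater than $\frac12$. Let $\mathbb G^j$ be the iterated integral of $G^j$ alone, and put

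$$(16)\qquad \Delta=\sum_j\alpha_j\mu_j+\sum_{i<j}\alpha_i\alpha_j(\tau_j/\tau_i)^\kappa .$$

Let $h$ be the power of two in $(\frac12n^{-10},n^{-10}]$. We call the multiples of $h$ *grid times*, and the intervals between consecutive grid times *cells*. A cell $I$ has left endpoint $I_-$, and a subscript $I$ denotes the increment over $I$.

PROPOSITION 3.8. *Assume $(\mathcal S)$, and let $\Xi$ be an adapted nonvanishing solution of $d\Xi=dG\,\Xi$. Then $\|\mathbb G^j_{s,t}\|_p\lesssim\alpha_j^2\ell$. For grid times $s<t$,*

$$(17)\qquad \Big\|\varphi(\Xi_t)-\varphi(\Xi_s)-\sum_{I\subset[s,t]}\sum_jV_aV_b\varphi(\Xi_{I_-})\,\mathbb G^{j,ab}_I\Big\|_p\lesssim\Delta\,\ell+n^{4/5}.$$

*The oscillation of $\varphi(\Xi)$ on an interval of length at most $h$ is bounded in every $L^p$.*

PROOF. Throughout the proof, $L$ denotes a factor $C(\log n)^C(1+\log\frac1\ell)^C$, where $C$ may change from line to line. In Steps 1 and 2 we assume $\ell\le1/n$.

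*Step 1: sums over frequencies.* We have $\sum_j\alpha_j+\sum_j\alpha_j^2+\Delta\le Ln$, and $\sum_jj\,(\ell\wedge\tau_j^\eta)\le L\ell$. For a set $J$ of indices write $M^J=\sum_{j\in J}M^j$, and similarly $G^J$. By (c), $\|[M^J]_{s,t}\|_p\le Ln\ell$.

Apply the Kolmogorov criterion to (b), with exponent $\frac14$ on $[s,t]$. It gives

$$\big\|\sup_{r\in[s,t]}|R^j_{s,r}|\big\|_p\lesssim\alpha_j\big((\ell\wedge\tau_j)^{1/4}\ell^{1/4}+\ell\big).$$

Consequently, uniformly in $J$,

$$(18)\qquad \sum_j\big\|\sup_{r\in[s,t]}|R^j_{s,r}|\big\|_p\le L(\ell^{1/2}+n\ell),\qquad \big\|\sup_{r\in[s,t]}|M^J_{s,r}|\big\|_p+\|G^J_{s,t}\|_p\le L(n\ell)^{1/2}.$$

*Step 2: iterated integrals.* Let $i\le j$. Let $g=M+R$ be an entry of $G^i$ and $g'=M'+R'$ an entry of $G^j$, with all processes recentered to vanish at $s$. By Lemma 2.1, (a) and (b),

$$\Big\|\int_s^tR'\,dg\Big\|_p\lesssim\alpha_i\alpha_j\ell\sum_{v=2^{-k}\ell}\Big[\Big(\frac v{\tau_i}\Big)^\kappa\Big(1\wedge\frac{\tau_j}v\Big)^{1/2}+v^{1/2}\Big].$$

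Since $0<\kappa<\frac12$, this yields

$$(19)\qquad \Big\|\int_s^tR'\,dg\Big\|_p\lesssim\alpha_i\alpha_j\ell\big((\tau_j/\tau_i)^\kappa+\ell^{1/2}\big).$$

Integration by parts, in the Young sense for products containing $g$ and in the Itô sense for $MM'$, gives

$$(20)\qquad \int_s^t g'\,dg=\int_s^t M'\,dM+[M,M']_{s,t}+R_tM'_t-\int_s^t R\,dM'+\int_s^t R'\,dg,$$

$$(21)\qquad \int_s^t g\,dg'=\int_s^t M\,dM'+\int_s^t R\,dM'+g_tR'_t-\int_s^t R'\,dg .$$

For $i=j$ every term is $O(\alpha_j^2\ell)$ in $L^p$. This is the bound on $\mathbb G^j$.

Now sum (20) and (21) over $i<j$.

- The iterated Itô integrals add up to a term $\mathbb M_{s,t}$ with $E_s\mathbb M_{s,t}=0$. It is the iterated integral of $\sum_jM^j$ minus those of the individual $M^j$, so its norm is at most $Ln\ell$.
- By (c), the brackets contribute $\lesssim\Delta\ell+L\ell$.
- In the terms $R_tM'_t$ and $\int R\,dM'$ we sum first over $j$. In the terms $g_tR'_t$ we sum first over $i$. By Step 1 and the Burkholder–Davis–Gundy inequality, they contribute at most $L(n\ell)^{1/2}(\ell^{1/2}+n\ell)$.
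- By (19), the remaining terms contribute $\lesssim\Delta\ell+Ln^2\ell^{3/2}$.

We obtain

$$(22)\qquad \mathbb G_{s,t}=\sum_j\mathbb G^j_{s,t}+\mathbb M_{s,t}+\mathbb D_{s,t},\qquad \|\mathbb D_{s,t}\|_p\lesssim\Delta\ell+L\big(n^{1/2}\ell+n^2\ell^{3/2}\big).$$

In particular $\|\mathbb G_{s,t}\|_p\le Ln^{3/2}\ell$.

*Step 3: regularity of the direction of $\Xi$.* By Proposition 2.3.2,

$$(23)\qquad \|\Gamma_{s,t}\|_p\le Ln^{3/4}\ell^{1/2},\qquad \ell\le1/n .$$

Together with (7), this proves the assertion on the oscillation. If $\psi$ is smooth and homogeneous of degree zero, then it is bounded, and (7) implies $|\psi(\Xi_t)-\psi(\Xi_s)|\lesssim1\wedge\Gamma_{s,t}$. Hence

$$(24)\qquad \|\psi(\Xi_t)-\psi(\Xi_s)\|_p\le Ln^{3/4}\ell^{1/2}$$

for all $\ell\le1$, the case $\ell>1/n$ being trivial. This applies to $\psi=V_a\varphi$.

*Step 4: summation over cells.* Write (7) for $\varphi$ on each cell, insert (22), and sum. From now on $L$ is a constant times a power of $\log n$.

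The cubic remainders contribute at most $Ln^{9/4}h^{1/2}$. The terms $\mathbb D_I$ contribute $\lesssim\Delta\ell+Ln^{1/2}$. The terms $\mathbb M_I$ and $\sum_jM^j_I$ are martingale differences with bounded adapted weights. By Burkholder's inequality they contribute at most $Lnh^{1/2}$ and $Ln^{1/2}$ respectively.

There remain the Riemann sums

$$S_j=\sum_{I\subset[s,t]}V_a\varphi(\Xi_{I_-})R^{j,a}_I .$$

By (b), $\|S_j\|_p\lesssim\alpha_j(\tau_j^{1/2}/h+\mu_j\ell)$. The indices with $\tau_j\le h^3$ therefore contribute $\lesssim\Delta\ell+Lh^{1/2}$.

There are $O(\log n)$ other indices. For each of them, compare the Riemann sums along the partitions $\{s,t\}\cup(2^{-k}\mathbb Z\cap[s,t])$, from $k=0$ until $2^{-k}=h$. The first sum has norm $O(\alpha_j)$. The refinement from $k$ to $k+1$ inserts at most $2^k$ points. By (24) and (b), it changes the sum by at most

$$2^k\cdot Ln^{3/4}2^{-k/2}\cdot\alpha_j2^{-k/2}$$

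in $L^p$. There are $O(\log n)$ refinements, so these indices contribute at most $Ln^{3/4}\lesssim n^{4/5}$ in total. $\square$

## 4. On an elliptic SDE driven by fractional Brownian motion.

### 4.1. *The equation.*

Let $\sigma$ be locally $\gamma$-Hölder continuous with $\frac1H-1<\gamma<1$.

DEFINITION 4.1. A *solution* is an $(\mathcal F_t)$-adapted process $X$, with paths that are Hölder continuous of every order less than $H$, such that $X=X_0+\int_0^\cdot\sigma(X)\,dB$ on $[0,T]$. It is *strong* if it is adapted to the augmented filtration of $B$.

The regularity of the paths is no restriction, since a Young integral against $B$ always has it. If $\sigma$ is bounded and globally $\gamma$-Hölder, a solution with $X_0=x$ exists on some filtered space, and pathwise uniqueness implies strong existence. See [15], Proposition 1.2, and [16], Appendix B.

LEMMA 4.2. *Let $\sigma$ be bounded and globally $\gamma$-Hölder. If $X$ solves the equation up to a stopping time $\zeta$, then $\|X_{s\wedge\zeta,\,t\wedge\zeta}\|_p\lesssim\ell^H$.*

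PROOF. Choose $H'<H$ with $H'(1+\gamma)>1$. Let $u$ and $v$ be $\ell^{H'}$ times the $H'$-Hölder seminorms on $[s,t]$ of $X_{\cdot\wedge\zeta}$ and of $B$ respectively. Young's inequality gives $u\le Cv(1+u^\gamma)$, so $u\lesssim v+v^{1/(1-\gamma)}$. By self-similarity, $\|v\|_p\lesssim\ell^H$. $\square$

### 4.2. *The difference of two solutions.*

Suppose that, up to a constant matrix, $\sigma=\sum_{j\ge1}\sigma_j$, where the terms are smooth and the series converges in $C^\gamma$. Attach to $\sigma_j$ a frequency $N_j$, and put $\tau_j=N_j^{-1/H}$.

Given two processes $Y^0,Y^1$, let $Y^\theta=\theta Y^1+(1-\theta)Y^0$. For $n\ge3$ define linear maps of $(z,z')\in\mathbb R^d\times\mathbb R$ by

$$(25)\qquad G^j_t(z,z')=\begin{cases}\Big(\displaystyle\int_0^1\!\!\int_0^t(z\cdot\nabla)\sigma_j(Y_r^\theta)\,dB_r\,d\theta,\ 0\Big),&j\le n,\\[3mm]\Big(z'N_n\displaystyle\int_0^t\big(\sigma_j(Y^1_r)-\sigma_j(Y^0_r)\big)\,dB_r,\ 0\Big),&j>n.\end{cases}$$

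As long as $Y^0$ and $Y^1$ are solutions, the process

$$\Xi=(Y^1-Y^0,\ 1/N_n)$$

solves $d\Xi=dG\,\Xi$ with $G=\sum_jG^j$. This follows from the fundamental theorem of calculus and the associativity of the Young integral.

In both applications below, each entry of $G^j$, for $j\ge2$, is $O(\alpha_j)$ times an average over $\theta$, or a difference, of integrals $g$ as in Section 3.2, with frequency $N_j$. We define $M^j$ by the same combination of the martingales $M$.

Once (12) is checked with $\mu=\mu_j$, conditions (a) and (b) of $(\mathcal S)$ follow from (13). The bracket in (c) is always $O(\alpha_i\alpha_j\ell)$, which proves (c) when $N_j<C_0N_i$. When $N_j\ge C_0N_i$, Proposition 3.5 gives in addition the bound $O(\alpha_i\alpha_j\tau_j^\eta)$, and (c) follows again.

### 4.3. *Existence and uniqueness at the critical exponent.*

THEOREM 4.3. *Let $\sigma:\mathbb R^d\to\mathbb R^{d\times m}$ be locally Hölder continuous of order $\frac1{2H}$, with rank $d$ at every point. Then two solutions of* (1) *on the same filtered space, with the same $B$ and the same initial point, are indistinguishable. If $\sigma$ is moreover bounded and globally $\frac1{2H}$-Hölder, then* (1) *has a unique strong solution.*

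PROOF. Only uniqueness has to be proved. Let $X,X'$ be two solutions, and $D=X-X'$. Fix $\rho>|x|$. Let $\zeta$ be the first time at which $|X|\vee|X'|=\rho$ or $|D|=\delta_0$, with $\zeta=T$ if there is no such time. For $\delta_0$ small enough, the matrices

$$A_t^\theta=\theta\sigma(X_{t\wedge\zeta})+(1-\theta)\sigma(X'_{t\wedge\zeta})$$

are elliptic with a deterministic constant. Multiplying $\sigma$ by a cutoff equal to one on the ball of radius $\rho$, we may assume that it is bounded and globally $\frac1{2H}$-Hölder.

By Lemma 4.2, $\|A^\theta_{s,t}\|_p\lesssim\ell^{1/2}$. Put $Y^\theta=x+\int_0^\cdot A^\theta dB$. Then $(Y^\theta,A^\theta)$ is an elliptic pair, and (12) holds with $\mu=1$ at every frequency. Up to time $\zeta$ we have $Y^1=X$ and $Y^0=X'$.

Take the Littlewood–Paley decomposition $\sigma=\sum_j\sigma_j$ with $N_j=2^{j-1}$. For $j\ge2$, the spectrum of $\sigma_j$ lies in $\{N_j/2\le|\xi|\le2N_j\}$, and

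$$\|\sigma_j\|_\infty\lesssim\tau_j^{1/2},\qquad \|\nabla\sigma_j\|_\infty\lesssim N_j\tau_j^{1/2}.$$

The low frequency part $\sigma_1$ has bounded derivatives. Hence $\|G^1_{s,t}\|_p\lesssim\ell^H$, and we may take $M^1=0$. So the processes (25) satisfy $(\mathcal S)$ with $\alpha_j=1\wedge2^{n-j}$ and $\mu_j=1$. In particular $\Delta+\sum_j\alpha_j^2\lesssim n$.

Let $\Xi^n$ solve $d\Xi^n=dG\,\Xi^n$ on $[0,T]$, starting from $(0,1/N_n)$. Its last coordinate is constant. By uniqueness for linear Young equations, it equals $(D,1/N_n)$ up to time $\zeta$. Fix dyadic times $s<t$. They are grid times for large $n$, and Proposition 3.8 gives

$$(26)\qquad \|\varphi(\Xi^n_t)-\varphi(\Xi^n_s)\|_2\lesssim n(t-s)+n^{4/5}.$$

On the event $\{t\le\zeta,\ D_s=0,\ D_t\ne0\}$, the variable in (26) divided by $n$ tends to $\log2$. By Fatou's lemma,

$$P(t\le\zeta,\ D_s=0,\ D_t\neq0)\lesssim(t-s)^2 .$$

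Sum this bound over a dyadic partition of $[0,t]$ and let the mesh tend to zero. Since $D_0=0$, we get $P(t\le\zeta,\ D_t\ne0)=0$.

By continuity, $D$ vanishes on $[0,\zeta]$. Thus $|D|$ does not reach $\delta_0$, and the solutions agree until they leave the ball of radius $\rho$. Let $\rho\to\infty$. $\square$

### 4.4. *Separation of trajectories.*

Let now $d=m=2$ and let $\sigma$ be given by (2). Write $N_j=j!$ and $a_j=(\log j)^2$, and let $\sigma_j$ be the $j$th term of $\sigma-I$. We take $\varepsilon>0$ so small that $|\sigma-I|\le\frac12$ and

$$(27)\qquad \big|\chi(e_j^\top\sigma(y),e_j^\perp)-\chi_0\big|\le\chi_0/8\qquad\text{for all }j\text{ and }y .$$

This is possible by Proposition 3.6.

PROPOSITION 4.4. *For every $T\in(0,1]$,*

$$\lim_{\rho\to0}\ \sup\ P\Big(X_0\ne X'_0,\ \sup_{t\le T}|X_t-X'_t|<\rho\Big)=0 .$$

*The outer supremum is over all filtered spaces and all pairs of solutions driven by the same $B$, with arbitrary $\mathcal F_0$-measurable initial values.*

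PROOF. Put $D=X-X'$, $Y^1=X$, $Y^0=X'$ and $A^\theta=\theta\sigma(X)+(1-\theta)\sigma(X')$. All constants below are independent of the pair of solutions.

*Step 1: hypothesis $(\mathcal S)$.* The process $G^j$ in (25) involves $Y^\theta$ only through the scalar $e_j\cdot Y^\theta$. By (3) and Lemma 4.2, $(e_j\cdot Y^\theta,e_j^\top A^\theta)$ is an elliptic pair in dimension one.

Since $e_j^\top\sigma_j=0$, the $j$th term of the series does not appear in $e_j^\top A^\theta$. Using Lemma 4.2 and the inequality $1\wedge v^H\le v^\nu$, we get for $\ell\le\tau_j$

$$\begin{aligned}\|e_j^\top A^\theta_{s,t}\|_p&\lesssim\sum_{i<j}a_i\tau_i^{1/2}(\ell/\tau_i)^H+\sum_{i>j}a_i\tau_i^{1/2}(\ell/\tau_i)^\nu\\&\le\tau_j^{1/2}(\ell/\tau_j)^\nu\Big[\sum_{i<j}a_i(\tau_j/\tau_i)^\kappa+\sum_{i>j}a_i(\tau_i/\tau_j)^{\kappa/2}\Big].\end{aligned}$$

As $\tau_j/\tau_{j-1}\le1/j$, the expression in brackets is $O(j^{-\kappa/4})$. Hence $(\mathcal S)$ holds with

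$$\alpha_j=a_j\Big(1\wedge\frac{N_n}{N_j}\Big),\qquad\mu_j=j^{-\kappa/4},$$

and (16) gives $\Delta\lesssim n^{1-\kappa/5}$.

*Step 2: the rate of separation.* Let $q$ be a large integer, $k=\lceil q^{9/10}\rceil$ and $n=q+k$. Put $\Xi=(D,1/N_n)$. Call a time interval *active* if, throughout it,

$$(28)\qquad 1/N_{n-1}\le|D_r|\le1/N_{q-k}.$$

We evaluate the main term of (17) on active intervals. Let $J=\{j:\sqrt n\le j<q-k\}$. The indices outside $J$ contribute, in $L^p$,

$$\lesssim\ell\sum_{j\notin J}\alpha_j^2\lesssim\ell\,n^{9/10}(\log n)^4\lesssim\ell\,n^{1-\kappa/5}.$$

For $j\in J$, the only nonzero block of $G^j$ is $\varepsilon a_j\,g^j\,e_j^\perp e_j^\top$, where

$$g^j=\int_0^1\!\!\int_0^\cdot N_j\tau_j^{1/2}\cos(N_je_j\cdot Y_r^\theta)\,e_j^\perp\cdot dB_r\,d\theta .$$

Since $g^j$ is scalar, the corresponding term of (17) is $\frac12\varepsilon^2a_j^2\,\psi_j(D_{I_-})\,(g^j_I)^2$, with

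$$\psi_j(z)=(e_j\cdot z)^2\,(e_j^\perp\cdot\nabla)^2\,\tfrac12\log(|z|^2+N_n^{-2}).$$

We have $|\psi_j|\le1$. Let $\vartheta_j$ be the angle between $z$ and $e_j$. If $|z|\ge1/N_{n-1}=n/N_n$, then

$$\psi_j(z)=\cos^2\vartheta_j\cos2\vartheta_j+O(n^{-2})=\tfrac14(1+2\cos2\vartheta_j+\cos4\vartheta_j)+O(n^{-2}).$$

Consecutive directions differ by $\pi/3$, so

$$(29)\qquad \psi_j(z)+\psi_{j+1}(z)+\psi_{j+2}(z)=\tfrac34+O(n^{-2}).$$

Next we replace $(g_I^j)^2$ by $\int_I\chi_j(r)\,dr$, where $\chi_j(r)=\chi(e_j^\top\sigma(X_r),e_j^\perp)$. Fix $j\in J$. Let $Z^\theta$ be the integrand of Section 3.2 for the parameter $\theta$, and put $\bar Z=\int_0^1Z^\theta d\theta$ and $\bar M=\int\bar Z\cdot dW$. Then $(g^j_I)^2-\int_I\chi_j$ is the sum of the four terms

$$(g_I^j)^2-\bar M_I^2,\qquad \bar M_I^2-\int_I|\bar Z|^2,\qquad\int_I(|\bar Z|^2-|Z^1|^2),\qquad\int_I(|Z^1|^2-\chi_j).$$

Because $j\ge\sqrt n$, the number $\tau_j$ is smaller than any given power of $h$ for large $n$. By (13) and Proposition 3.6, the first and fourth terms are $O(h^{3/2})$ in $L^p$. The second is a martingale difference of norm $O(h)$. Summed over the cells with the weights $\psi_j(D_{I_-})$, these three terms give $O(h^{1/2})$.

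On an active interval, $N_j|D_r|+|\sigma(X_r)-\sigma(X'_r)|\lesssim1/n$. By Lemma 3.2, the third term is then at most $Cn^{-1}\int_I(1+|\beta_r|_{N_j})^3dr$ in absolute value. So on active intervals the total cost of the replacement, summed over $j\in J$, is dominated by a variable of norm $O((\log n)^4)$.

Group the indices in threes and use (27) and (29). On an active cell $I$, for $r\in I$,

$$\sum_{j\in J}a_j^2\,\psi_j(D_{I_-})\,\chi_j(r)\ge\Big(\frac{\chi_0}4-\frac{\chi_0}8-o(1)\Big)\sum_{j\in J}a_j^2,\qquad\sum_{j\in J}a_j^2\sim n(\log n)^4 .$$

We conclude from (17) that there is $c>0$ with the following property. For each pair of grid times $s<t$ there is a variable $\mathcal E_{s,t}\ge0$ with $\|\mathcal E_{s,t}\|_p\lesssim n^{1-\kappa/5}\ell+n^{4/5}$ such that, if $[s,t]$ is active,

$$\varphi(\Xi_t)-\varphi(\Xi_s)\ge2c\,n(\log n)^4\,\ell-\mathcal E_{s,t}.$$

There are $O(n^{20})$ pairs of grid times. By Markov's inequality with $p$ large, there is an event $\Omega_q$ with $P(\Omega_q^c)\lesssim q^{-2}$ on which the following holds: $\mathcal E_{s,t}\le n\ell+n^{5/6}$ for all these pairs, and $\varphi(\Xi)$ oscillates by at most $\sqrt n$ on each cell intersected with $[0,T]$. For large $q$ we obtain, on $\Omega_q$,

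$$(30)\qquad \varphi(\Xi_t)-\varphi(\Xi_s)\ge c\,n(\log n)^4(t-s)-2n^{5/6}\qquad\text{for every active interval }[s,t].$$

*Step 3: passage through the scales.* We work on $\Omega_q$. Suppose that $1/N_{q+1}\le|D_s|\le1/N_q$ at some time $s$. In the range (28), $\varphi(\Xi)$ and $\log|D|$ differ by at most one.

To leave (28) at its lower end, $\varphi(\Xi)$ would have to decrease by at least $(k-2)\log q-1$. This exceeds $2n^{5/6}$, so (30) excludes it. While (28) holds, $\varphi(\Xi)$ can increase by at most $Ck\log q$. By (30) again, unless time $T$ comes first, $|D|$ reaches $1/N_{q-k}$ after a time at most

$$\frac{Ck}{q(\log q)^3}\le C\sum_{q-k<i\le q}\frac1{i(\log i)^3}.$$

The series $\sum_ii^{-1}(\log i)^{-3}$ converges. Choose $q_0$ so large that $C\sum_{i>q_0/2}i^{-1}(\log i)^{-3}<T$.

On $\bigcap_{q\ge q_0}\Omega_q$, if $0<|D_0|<1/N_{q_0}$, we can apply the preceding argument repeatedly, replacing $q$ by $q-k$ each time. The successive ranges of $i$ are disjoint. Hence $|D|$ reaches $1/N_{q_0}$ before time $T$, and

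$$P\Big(D_0\ne0,\ \sup_{t\le T}|D_t|<1/N_{q_0}\Big)\lesssim\sum_{q\ge q_0}q^{-2}.$$

Let $q_0\to\infty$. $\square$

### 4.5. *Nonexistence of strong solutions.*

For $d=m>2$ we extend (2) to a block diagonal matrix. The first block is (2), evaluated at the first two coordinates, and the second block is the identity.

THEOREM 4.5. *Let $d=m\ge2$, and let $\sigma$ be given by* (2) *with $\varepsilon>0$ sufficiently small. This coefficient is bounded and uniformly elliptic, and it satisfies* (3). *In particular it is $\gamma$-Hölder continuous for every $\gamma<\frac1{2H}$.*

*For every $x\in\mathbb R^d$, every $T>0$ and every solution $X$ of* (1) *on $[0,T]$, the conditional law of $X$ given $W$ almost surely has no atom. Consequently:*

1. *equation* (1) *has no strong solution;*
2. *there are two solutions, with the same noise and the same initial point, which almost surely differ on $[0,T]$;*
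3. *for almost every path of $B$, the Young equation* (1) *has uncountably many solutions.*

PROOF. We may assume $T\le1$. The idea is to separate two copies of $X$ by a very small Cameron–Martin shift and then apply Proposition 4.4.

Let $\phi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $0<t_0<T/2$ put

$$\mathsf k(t)=t_0^{H+\nu/2}\phi(t/t_0)\,(1,0,\dots,0).$$

Define $\mathsf h$ by $\mathsf h=0$ on $(-\infty,0]$ and

$$\mathsf h'(t)=c\int_0^t(t-r)^{-\kappa}\,\mathsf k''(r)\,dr .$$

For a suitable $c=c(H)$, the beta integral gives $\int_0^tK(t-r)\mathsf h'(r)\,dr=\mathsf k(t)$. Thus replacing $W$ by $W+\mathsf h$ replaces $B$ by $B+\mathsf k$. Since $\int\phi''=0$, we have $\mathsf h'(t)=O(t^{-1-\kappa})$ at infinity. By scaling,

$$\|\mathsf h'\|_{L^2(0,\infty)}=Ct_0^{\nu/2}.$$

The law of $W+\mathsf h$ is therefore equivalent to that of $W$, and converges to it in total variation as $t_0\to0$.

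Let $\pi(W,\cdot)$ be the conditional law of $X$ given $W$. Construct a triple $(W,X,X')$ such that, given $W$, the pair $(X,X')$ has law

$$\pi(W,\cdot)\otimes\pi(W+\mathsf h,\cdot).$$

The restrictions of both factors to $[0,t]$ depend, almost surely, only on $W$ up to time $t$. Hence, as in the construction of Yamada and Watanabe [19], $W$ is a Brownian motion for the augmented filtration of the triple.

The process $X$ solves (1), and $X'$ solves (1) with $B+\mathsf k$ in place of $B$. Since $\mathsf k$ is constant after $t_0$, both are solutions driven by $B$ on $[t_0,T]$.

By (8), $X_{t_0}-x-\sigma(x)B_{t_0}=o(t_0^{H+\nu/2})$ in probability. By convergence in total variation, the same holds for $X'_{t_0}-x-\sigma(x)(B_{t_0}+\mathsf k(t_0))$. The vector $\sigma(x)\mathsf k(t_0)$ lies in the plane of the first two coordinates and has length at least $\frac12t_0^{H+\nu/2}$. So the projections of $X_{t_0}$ and $X'_{t_0}$ on that plane differ with probability tending to one.

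Apply Proposition 4.4 to these projections on $[t_0,t_0+T/2]$. We obtain

$$(31)\qquad \lim_{\rho\to0}\ \limsup_{t_0\to0}\ P\Big(\sup_{t\le T}|X_t-X'_t|<\rho\Big)=0 .$$

On the other hand, $\pi(W+\mathsf h,\cdot)\to\pi(W,\cdot)$ in probability, for the topology of weak convergence. Indeed, by Lusin's theorem $w\mapsto\pi(w,\cdot)$ is uniformly continuous on a compact set of paths whose probability is arbitrarily close to one. For small $t_0$, both $W$ and $W+\mathsf h$ lie in that set with high probability, and $\mathsf h\to0$ locally uniformly.

Thus $(X,X')$ converges in law to a pair of copies of $X$ that are conditionally independent given $W$. The event in (31) is open, so the portmanteau theorem shows that these two copies coincide with probability zero. In other words, $\pi(W,\cdot)\otimes\pi(W,\cdot)$ almost surely gives no mass to the diagonal, and $\pi(W,\cdot)$ has no atom.

A strong solution would have a Dirac mass as its conditional law, which proves 1. A solution exists on some filtered space, and its two conditionally independent copies prove 2. Finally, $\pi(W,\cdot)$ is an atomless probability measure carried by the solutions of the Young equation driven by $B$, which proves 3. $\square$

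## References

[1] BAHOURI, H., CHEMIN, J.-Y. and DANCHIN, R. (2011). *Fourier Analysis and Nonlinear Partial Differential Equations*. Springer, Heidelberg.

[2] BARLOW, M. T. (1982). One dimensional stochastic differential equations with no strong solution. *J. London Math. Soc.* **26** 335–347.

[3] BAXENDALE, P. and HARRIS, T. E. (1986). Isotropic stochastic flows. *Ann. Probab.* **14** 1155–1179.

[4] CATELLIER, R. and GUBINELLI, M. (2016). Averaging along irregular curves and regularisation of ODEs. *Stochastic Process. Appl.* **126** 2323–2366.

[5] COVIELLO, R. and RUSSO, F. (2007). Nonsemimartingales: stochastic differential equations and weak Dirichlet processes. *Ann. Probab.* **35** 255–308.

[6] DAVIE, A. M. (2008). Differential equations driven by rough paths: an approach via discrete approximation. *Appl. Math. Res. Express*, Art. ID abm009.

[7] FRIZ, P. K. and HAIRER, M. (2020). *A Course on Rough Paths*, 2nd ed. Springer, Cham.

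[8] FRIZ, P. K. and VICTOIR, N. B. (2010). *Multidimensional Stochastic Processes as Rough Paths*. Cambridge Univ. Press.

[9] GORDIN, M. I. (1969). The central limit theorem for stationary processes. *Dokl. Akad. Nauk SSSR* **188** 739–741.

[10] HAIRER, M. and LI, X.-M. (2022). Generating diffusions with fractional Brownian motion. *Comm. Math. Phys.* **396** 91–141.

[11] HESS-CHILDS, E. and ROWAN, K. (2026). Sharp pathwise nonuniqueness for additive SDEs. arXiv:2604.23883.

[12] LÊ, K. (2020). A stochastic sewing lemma and applications. *Electron. J. Probab.* **25**, Paper No. 38.

[13] LE JAN, Y. and RAIMOND, O. (2002). Integration of Brownian vector fields. *Ann. Probab.* **30** 826–873.

[14] LYONS, T. (1994). Differential equations driven by rough signals (I): an extension of an inequality of L. C. Young. *Math. Res. Lett.* **1** 451–464.

[15] MATSUDA, T. and MAYORCAS, A. (2023). Pathwise uniqueness for multiplicative Young and rough differential equations driven by fractional Brownian motion. arXiv:2312.06473.

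[16] MATSUDA, T. and PERKOWSKI, N. (2024). An extension of the stochastic sewing lemma and applications to fractional stochastic calculus. *Forum Math. Sigma* **12**, Paper No. e52.

[17] RUSSO, F. and VALLOIS, P. (2007). Elements of stochastic calculus via regularization. *Séminaire de Probabilités XL. Lecture Notes in Math.* **1899** 147–185. Springer, Berlin.

[18] VIENS, F. and ZHANG, J. (2019). A martingale approach for fractional Brownian motions and related path dependent PDEs. *Ann. Appl. Probab.* **29** 3489–3540.

[19] YAMADA, T. and WATANABE, S. (1971). On the uniqueness of solutions of stochastic differential equations. *J. Math. Kyoto Univ.* **11** 155–167.

[20] YOUNG, L. C. (1936). An inequality of the Hölder type, connected with Stieltjes integration. *Acta Math.* **67** 251–282.
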